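\documentclass[10pt]{amsart}
\usepackage{amssymb,amscd,mathrsfs}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{introrem}{Remark}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{construction}[subsubsection]{Construction}
\newtheorem{example}[subsubsection]{Example}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{subsubsection}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tO}{\widetilde{\mathcal{O}}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\uG}{\underline{G}}
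\newcommand{\cG}{\mathcal{G}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\Prism}{\boldsymbol{\Delta}}
\newcommand{\syn}{\mathrm{syn}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\BT}[2][G,\mu]{\mathrm{BT}^{#1}_{#2}}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rank}{rank}

\begin{document}
\title{Apertures for non-minuscule cocharacters and the different}
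\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gardner and Madapusi proved Drinfeld's conjecture that truncated $(G,\mu)$-apertures, the group-theoretic analogues of truncated $p$-divisible groups, form smooth Artin stacks when $G$ is defined over $\Z_p$ and $\mu$ is $1$-bounded. We construct such stacks for groups over the ring of integers of a finite extension $E$ of $\Q_p$, and show that ramification in $E$ allows $\mu$ to be arbitrary. If the adjoint weights of $\mu$ lie in $[-\ell,\ell]$, the stacks exist modulo a higher different $\fd_\ell$ of $E$, and the congruence may be imposed either on the base or on the truncation level. They satisfy Grothendieck--Messing theory, with an affine Schubert cell in place of the flag variety. For $\ell=1$ there is no congruence. For $\ell=2$ and any ramified $E$, we obtain apertures of types $G_2$, $F_4$ and $E_8$. In particular, Witt vector shtukas of type $\mu$ have a canonical deperfection with Noetherian universal deformation rings whenever $\ell$ is at most the ramification index.
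\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper extends the moduli theory of $p$-divisible groups with $G$-structure to cocharacters that are not minuscule.

Let $G$ be a smooth affine group scheme over $\Z_p$, and let $\mu$ be a cocharacter whose weights on $\Lie G$ are at most $1$. Drinfeld \cite{Dr} conjectured, and Gardner and Madapusi \cite{GM} proved, that $G$-torsors of type $\mu$ on the mod-$p^n$ syntomification form a smooth $p$-adic formal Artin stack. Its points are called $n$-truncated $(G,\mu)$-\emph{apertures}. For reductive $G$, the hypothesis says that $\mu$ is minuscule, which leaves only the trivial cocharacter in types $G_2$, $F_4$ and $E_8$. The hypothesis appears essential, because syntomic cohomology in weights greater than $1$ is not representable \cite[\S 1.4]{GM}. Yet local shtukas in equal characteristic have a good deformation theory for every $\mu$ \cite{HV}.

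We will show that ramified coefficients close this gap, to an extent measured by the different. Let $E/\Q_p$ have degree $m$ and ramification index $e$. Choose a generator $\theta$ of the $\Z_p$-algebra $\cO_E$, with minimal polynomial $F$, and write
\[
F(\theta+z)=c_1z+c_2z^2+\cdots+c_mz^m,\qquad \fd_\ell=(c_1,\ldots,c_{\ell-1})\subset\cO_E .
\]
The \textbf{higher differents} $\fd_\ell$ do not depend on $\theta$. We have $\fd_1=0$, the ideal $\fd_2$ is the usual different, and $\fd_\ell$ is a proper ideal exactly when $\ell\le e$.

From now on, $G$ is a smooth affine group scheme over $\cO_E$ with connected fibers. We fix a cocharacter $\mu$ of $G$ over the ring of integers $\cO$ of a finite unramified extension of $E$, with residue field $k$. Let $\fg_i\subset\Lie G_{\cO}$ be the summand on which $\mu(s)$ acts by $s^i$, and choose $\ell\ge1$ with
\[
\fg_i=0\quad\text{for }|i|>\ell .
\]
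In \S\ref{subsec:defns} we define prestacks $\BT{n}$ of $n$-truncated $(G,\mu)$-apertures in the two situations of the next theorem. When $E=\Q_p$ and $\ell=1$, they are those of \cite{GM}. The prime $p$ is arbitrary.

\begin{introthm}\label{thm:A}
The prestack $\BT{n}$ is a quasi-compact smooth $p$-adic formal Artin stack of relative dimension $0$, with quasi-affine diagonal, in each of the following cases:
\begin{enumerate}
\item[(I)] over $\cO$, for every $n\ge1$ such that $p^n$ divides $\fd_\ell$;
\item[(II)] over $\cO/\fd_\ell\cO$, for every $n\ge 1$, provided that $\ell\le e$.
\end{enumerate}
In either case, the truncation maps between consecutive levels are smooth and surjective.
\end{introthm}

\begin{introrem}
For $E=\Q_p(p^{1/p^r})$, the coefficient $c_j$ is divisible by $\binom{p^r}{j}$, so $p^n$ divides $\fd_\ell$ once $p^{r-n+1}\ge\ell$. Thus, for \emph{every} split reductive group, \emph{every} cocharacter and \emph{every} $n$, case (I) gives a smooth formal stack over $\cO_E$ for a suitable $E$. The coroot of the highest root has $\ell=2$, so case (II) gives apertures of type $E_8$, at all levels, for any ramified $E$. For $\ell=1$ the two cases coincide and there is no condition on $E$. This is a version with coefficients of Drinfeld's conjecture.
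\end{introrem}

To describe the deformation theory, put $\uG=\Res_{\cO_E/\Z_p}G$. The parabolic subgroup of \cite{GM} is replaced by a smooth closed subgroup $P_\mu\subset\uG$ of codimension
\[
\delta=\sum_{i>0}i\cdot\rank\fg_i .
\]
If $G$ is split reductive and $\mu$ is dominant, then $\delta=\langle2\rho,\mu\rangle$, and $\uG/P_\mu$ is the Schubert cell $\Gr_\mu$ in the affine Grassmannian for power series in $z$. For a stack $Y$, write $Y^{(n)}(C)=Y(C/{}^{\mathbb L}p^n)$. In case (II), write $\BT{\infty}=\varprojlim_n\BT{n}$.

\begin{introthm}[Grothendieck--Messing theory]\label{thm:B}
For every nilpotent divided power thickening $C'\twoheadrightarrow C$ of algebras over the base ring in Theorem \ref{thm:A}, there is a Cartesian square
\[
\begin{CD}
\BT{n}(C')@>>>BP_\mu^{(n)}(C')\\
@VVV@VVV\\
\BT{n}(C)@>>>BP_\mu^{(n)}(C)\times_{B\uG^{(n)}(C)}B\uG^{(n)}(C').
\end{CD}
\]
In case \textup{(II)}, every point of $\BT{\infty}$ over a perfect field $\kappa$ has a universal deformation ring. It is a power series ring in $\delta$ variables over $W(\kappa)\otimes_{W(k)}\cO/\fd_\ell\cO$.
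\end{introthm}

Here is what the points of these stacks are. Let $R$ be a quasiregular semiperfectoid (qrsp) $\cO$-algebra with initial prism $(\Prism_R,I)$. Put $B=\Prism_R\otimes_{\Z_p}\cO_E$, with $\varphi$ acting on the first factor. The kernel $\fc$ of the natural map $B\to\Prism_R/I$ is an invertible ideal. The cocharacter $\mu$ gives a cocharacter $\tilde\mu$ of $G_B$; see \S\ref{subsec:bigcell}. Below, torsors under $G(B)$ and $G(B[1/\fc])$ are taken on the $p$-completely \'etale site of $R$. We write $\pi$ for a uniformizer of $E$ and $\varphi_E$ for the $\cO_E$-linear Frobenius of the ramified Witt vectors.

\begin{introthm}\label{thm:C}
Suppose that $\ell\le e$, and that $R$ is a qrsp algebra over $\cO/\fd_\ell\cO$.
\begin{enumerate}
\item $\BT{\infty}(R)$ is the groupoid of $G(B)$-torsors $Q$ with an isomorphism $\Phi:\varphi^*Q[1/\fc]\xrightarrow{\simeq}Q[1/\fc]$ that, in suitable local trivializations of $Q$, lies in $G(B)\cdot\varphi(\tilde\mu)(\xi)^{-1}$. Here $\xi$ is a local generator of $\fc$.
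\item If $R$ is a perfect $k$-algebra, this is the groupoid of Witt vector $G$-shtukas over $W_{\cO_E}(R)$ whose Frobenius lies \'etale locally in the $G(W_{\cO_E}(R))$-double coset of $\varphi_E(\mu)(\pi)^{-1}$.
\end{enumerate}
\end{introthm}

So, for $\ell\le e$, the stack of Witt vector shtukas of type $\mu$ has a canonical extension from perfect rings to all $\cO/\fd_\ell\cO$-algebras, with Noetherian deformation rings. For general linear groups, this extension is a classical moduli problem.

\begin{introthm}\label{thm:D}
Let $G=\GL_h$ and $\mu(s)=\mathrm{diag}(s^{a_1},\ldots,s^{a_h})$, with $0\le a_j\le\ell\le e$. Let $C$ be a discrete $\cO_E/\fd_\ell$-algebra in which $p$ is nilpotent. Then $\BT{\infty}(C)$ is the groupoid of $p$-divisible groups of height $hm$ over $C$, with an action of $\cO_E$, whose Lie algebra is flat locally isomorphic to $\bigoplus_jC[z]/(z^{a_j})$, with $\theta$ acting by $\theta+z$.
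\end{introthm}

For $\ell=1$, this classifies $\pi$-divisible modules with strict $\cO_E$-action over arbitrary $p$-adic bases.

\begin{introrem}
The closest earlier results are the following.
\begin{itemize}
\item The representability theorem of \cite[\S 8]{GM} is the main input to our proofs. The problem of allowing coefficients in $\cO_E$ is raised in \cite[\S 1.2]{GM}, where work of Gardner on it is announced.
\item Ito \cite{Ito1,Ito2} studies $G$-displays over $\cO_E$-prisms (see also Marks \cite{Ma}) and constructs universal deformations for $1$-bounded $\mu$. Formal $\pi$-divisible modules are classified by Ahsendorf--Cheng--Zink \cite{ACZ}.
\item Lau \cite{Lau} defines $G$-displays for arbitrary $\mu$, with a deformation theory in the $1$-bounded case. Over perfect rings, arbitrary $\mu$ can be treated using the Witt vector affine Grassmannian of Zhu \cite{Zhu} and Bhatt--Scholze \cite{BS17}. For its behavior over close local fields, see Bartling--Ito \cite{BI}.
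\item It is known that a large coefficient field makes room for non-minuscule data in characteristic $p$. Non-minuscule Schubert varieties occur in the local models of Pappas--Rapoport \cite{PR}, and the special fibers in Theorem \ref{thm:D} correspond to strata of those models. B\"ultel \cite{Bu} constructs abelian schemes in characteristic $p$ with exceptional monodromy.
\end{itemize}
To our knowledge, the algebraicity for $\ell\ge2$ and general $G$, and the role of the higher differents, are new.
\end{introrem}

\begin{introrem}
The results have definite limits. They say nothing new for $E=\Q_p$. We treat objects of type exactly $\mu$, and construct neither their degenerations to smaller types nor any global moduli spaces. For non-reductive $G$ we bound the weights on both sides, whereas \cite{GM} bounds them only from above. The condition on $\fd_\ell$ is exactly what the method needs (Remark \ref{rem:sharp}), but we do not prove non-algebraicity when it fails. For $\ell\ge2$, cases (I) and (II) are parallel constructions, and we do not compare them where both are defined.
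\end{introrem}

\subsection{Method of proof}

The adjoint Frobenius of an object of type $\mu$ has a pole of order up to $\ell$ along $\fc$. The first observation is that the Hodge--Tate ideal $I$ is divisible by $\fc^\ell$ precisely where $\fd_\ell$ vanishes. There, once the $\cO_E$-action is forgotten, the pole is a \emph{simple} pole along $I$. We deduce that the twists by $\fc^i$, for $|i|\le\ell$, extend to vector bundles $\sL_i$ on the Nygaard filtered prismatization, with Hodge--Tate weights in $\{-1,0,1\}$.

The difficulty is to pass from the Lie algebra to the group. The $\sL_i$ are in general not invertible modules over the coefficient algebra $\sL_0$, and the twists with $|i|>\ell$ need not be vector bundles. So one cannot twist $G$ by $\mu$ in the usual way. Instead, we consider the $\Gm$-equivariant maps from $\Spec\bigoplus_i\sL_i$ to $G$. The big cell of $G$ is freely generated over the centralizer of $\mu$ by coordinates of degrees in $[-\ell,\ell]$, so equivariant maps into it only involve the good twists. These maps generate a smooth quasi-affine group scheme $\cG$. Its classifying stack descends to the syntomification and is $1$-bounded in the sense of \cite{GM}, even though $\mu$ is not. No representation of $G$ is used.

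\subsection{Structure of the paper}

Section \ref{sec:input} states the results that we import. Section \ref{sec:twists} constructs the twists $\sL_i$, and Section \ref{sec:groups} contains the group theory. Theorems \ref{thm:A} and \ref{thm:B} are proved in Section \ref{sec:main}, Theorem \ref{thm:C} in Section \ref{sec:explicit}, and Theorem \ref{thm:D} in Section \ref{sec:pdiv}.

\section{Notation and other conventions}\label{sec:notation}

\begin{enumerate}
\item Unadorned tensor products are over $\Z_p$. As in \cite{GM}, a $p$-adic formal stack is a functor on $p$-nilpotent animated rings, extended to $p$-complete rings by taking limits. All rings in Sections \ref{sec:twists} and \ref{sec:groups} are discrete.

\item For a $p$-complete ring $R$ we have the stacks $R^{\Prism}$, $R^{\cN}$ and $R^{\syn}$. The last is obtained by gluing the two disjoint open immersions $j_{\dR},j_{\HT}:R^{\Prism}\to R^{\cN}$. We write $x^{\cN}_{\dR}:\Aff^1/\Gm\times\Spf R\to R^{\cN}$ for the filtered de Rham point. An integer $i$ is a \textbf{Hodge--Tate weight} of a perfect complex on $R^{\cN}$ if its pullback along $x^{\cN}_{\dR}$ has $\gr^{-i}\neq0$.

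\item For an $\cO_E$-algebra $C$, put $z=1\otimes\theta-\theta\otimes1\in C\otimes\cO_E$. Then $C\otimes\cO_E=C[z]/(F(\theta+z))$, and $z$ generates the kernel of the multiplication map to $C$.

\item We treat the two cases of Theorem \ref{thm:A} together, by fixing a pair $(R_0,\Lambda)$ of one of the following kinds:
\begin{enumerate}
\item[(I)] $R_0=\cO$ and $\Lambda=\Z/p^N\Z$, where $N\ge1$ and $p^N$ divides $\fd_\ell$;
\item[(II)] $R_0=\cO/\fd_\ell\cO$ and $\Lambda=\Z_p$, where $\ell\le e$.
\end{enumerate}
In both cases $\fd_\ell$ vanishes in $R_0\otimes\Lambda$. The level $n$ is always such that $\Z/p^n\Z$ is a quotient of $\Lambda$.

\item Since $G$ is smooth and $\cO_E$ is finite over $\Z_p$, we may identify $\uG$-torsors over $C$ with $G$-torsors over $C\otimes\cO_E$.
\end{enumerate}

\section{Frames and $1$-bounded stacks}\label{sec:input}

\subsection{Nygaard filtered prismatic cohomology}\label{subsec:frames}

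\subsubsection{}
A \textbf{test algebra} is a qrsp $R_0$-algebra $R$, required in case (I) to be $p$-torsion free. For such an $R$, put
\[
A=\Prism_R\otimes\Lambda,\qquad\overline A=A/IA,\qquad R_\Lambda=R\otimes\Lambda,
\]
and give $A$ the Nygaard filtration. We write $I$ also for $IA$. We will use the following facts.
\begin{itemize}
\item $A$ is discrete, and $I$ is generated by a non-zero divisor $d$.
\item $\Fil^rA=\varphi^{-1}(I^r)$ for $r\ge0$, and $A/\Fil^1A=R_\Lambda$. In particular, $\varphi$ induces an injection $R_\Lambda\to\overline A$, through which we regard $\overline A$ as an $\cO$-algebra.
\item The surjection $A\to R_\Lambda$ is Henselian \cite[\S 5.4]{GM}.
\end{itemize}
For $\Lambda=\Z_p$, the first two facts are in \cite[Proposition 7.10 and Theorem 12.2]{BS22}. There, $\varphi/d^r$ identifies $\gr^r\Prism_R$ with the $r$-th step of the conjugate filtration on $\Prism_R/I$, whose graded pieces are $p$-completely flat over $R$. In case (I) these pieces are $p$-torsion free, so both facts persist modulo $p^N$.

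\subsubsection{}\label{sss:rees}
Let $\sA=\bigoplus_{r\in\Z}\Fil^rA\cdot t^{-r}$ be the Rees algebra. There are two maps $\tau,\sigma:\Spec A\to(\Spec\sA)/\Gm$. The first is the locus $t\ne0$. The second is induced by $\varphi:\sA\to\bigoplus_{r\in\Z}I^rt^{-r}$. After choosing $d$, it is given by $at^{-r}\mapsto\varphi(a)/d^r$.

By a theorem of Bhatt--Lurie, in the form given in \cite[\S\S 6.10--6.11]{GM}, $R^{\cN}\otimes\Lambda$ is functorially the $(p,I)$-adic completion of $(\Spec\sA)/\Gm$. The maps $\tau$ and $\sigma$ become $j_{\dR}$ and $j_{\HT}$, and $x_{\dR}^{\cN}$ is induced by $\sA\to R_\Lambda[t]$.

The ring $R_0$ is quasisyntomic. So it has a quasisyntomic cover $R_\infty$ whose completed tensor powers over $R_0$ are all test algebras. The map $R_\infty^{\cN}\to R_0^{\cN}$ is a flat cover, and its \v Cech nerve is obtained by applying $(-)^{\cN}$ to these tensor powers \cite[\S 6.12]{GM}.

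\subsection{The representability theorem}\label{subsec:GM}

\subsubsection{}
Let $\cX\to R_0^{\syn}\otimes\Z/p^n\Z$ be a smooth relative Artin $1$-stack with quasi-affine diagonal. Pull it back along $x_{\dR}^{\cN}$, and let $X$ be its fiber over the open point of $\Aff^1/\Gm$. Let $X^0$ be an open substack of its stack of sections over $B\Gm$. The pair $(\cX,X^0)$ is \textbf{$1$-bounded} if, along the sections in $X^0$, the relative tangent complex of $\cX$ has Hodge--Tate weights at most $1$. The \textbf{attractor} $X^-$ is the stack of sections over $\Aff^1/\Gm$ whose restriction to $B\Gm$ lies in $X^0$.

For an $R_0$-algebra $C$, let $\Gamma_{\syn}(\cX)(C)$ be the space of sections of $\cX$ over $C^{\syn}\otimes\Z/p^n\Z$ whose restriction to $B\Gm\times\Spec C/{}^{\mathbb L}p^n$ lies in $X^0$. Define $\Gamma_{\cN}(\cX)$ in the same way using $C^{\cN}$. Let $\Gamma_{\Prism}(\cX)(C)$ be the space of all sections over $C^{\Prism}\otimes\Z/p^n\Z$. Thus $\Gamma_{\syn}(\cX)$ is the equalizer of $j_{\dR}^*,j_{\HT}^*:\Gamma_{\cN}(\cX)\to\Gamma_{\Prism}(\cX)$.

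Since $R_0$ is excellent, the results of \cite[\S\S 8.6 and 8.8]{GM} give:

\begin{theorem}[Gardner--Madapusi]\label{thm:GM}
Suppose that $(\cX,X^0)$ is $1$-bounded.
\begin{enumerate}
\item $\Gamma_{\syn}(\cX)$ is a locally almost finitely presented derived $p$-adic formal Artin $1$-stack over $R_0$, with quasi-affine diagonal. It is quasi-compact if $X^0$ and $X^-$ are.
\item For a nilpotent divided power thickening $C'\twoheadrightarrow C$, the map $\Gamma_{\syn}(\cX)(C')\to\Gamma_{\syn}(\cX)(C)$ is a base change of
\[
X^{-,(n)}(C')\to X^{-,(n)}(C)\times_{X^{(n)}(C)}X^{(n)}(C').
\]
The cotangent complex of $\Gamma_{\syn}(\cX)$ over $R_0$ is the pullback of $\mathbb L_{X^{-,(n)}/X^{(n)}}$.
\item If the relative tangent complex of $\cX$ is $1$-connective, then reduction from level $n$ to level $n-1$ is smooth and surjective over $k$.
\item Restriction along $j_{\dR}$ and $x^{\cN}_{\dR}$ gives $\Gamma_{\cN}(\cX)\simeq\Gamma_{\Prism}(\cX)\times_{X^{(n)}}X^{-,(n)}$.
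\end{enumerate}
\end{theorem}

\section{Higher differents and twists}\label{sec:twists}

\subsection{Dividing the Hodge--Tate ideal}

\begin{lemma}\label{lem:different}
For an $\cO_E$-algebra $C$, the $C$-module $(C\otimes\cO_E)/(z^\ell)$ is locally free of rank $\ell$ if and only if $\fd_\ell C=0$. In particular, $\fd_\ell$ is independent of $\theta$. It is a proper ideal if and only if $\ell\le e$.
\end{lemma}
\begin{proof}
The module $C[z]/(z^\ell,F(\theta+z))$ is generated by $1,z,\ldots,z^{\ell-1}$. It is locally free of rank $\ell$ exactly when these form a basis, that is, when $z^\ell$ divides $F(\theta+z)$ in $C[z]$. The ideal $(z)$ does not depend on $\theta$. Finally, $F$ is modulo $p$ the $e$-th power of a separable polynomial, so the residue class of $\theta$ is a root of multiplicity $e$.
\end{proof}

\subsubsection{}
For the rest of this section, $R$ is a test algebra. Put $B=A\otimes\cO_E$ and $y=1\otimes\theta$, and let $\varphi$ act on $B$ through $A$. Let $\fc$ be the kernel of $B\to\overline A\otimes\cO_E\to\overline A$. Choose $x\in A$ lifting $\theta\in R_\Lambda$, and put
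\[
b_j=(y-x)^j\qquad(0\le j<m).
\]
Both $(b_j)$ and $(\varphi(b_j))$ are $A$-bases of $B$. The element $b_j$ maps to $z^j\in R_\Lambda\otimes\cO_E$, and $\varphi(b_j)$ maps to $z^j\in\overline A\otimes\cO_E$.

\begin{proposition}\label{prop:divide}
The ideal $\fc$ is invertible, and $IB\subset\fc^\ell$. For $0\le i\le\ell$, the ideal $\fc^i$ has the $A$-basis
\[
d\varphi(b_0),\ldots,d\varphi(b_{i-1}),\ \varphi(b_i),\ldots,\varphi(b_{m-1}).
\]
\end{proposition}
\begin{proof}
The ideal $(z)\subset\overline A\otimes\cO_E$ is the $\overline A$-span of $z,\ldots,z^{m-1}$. So its preimage $\fc$ has the stated basis for $i=1$. The same holds with $\Prism_R$ in place of $A$, and it suffices to prove invertibility over $\Prism_R$.

Let $\kappa$ be the residue field of a maximal ideal of $\Prism_R$. It is a quotient of $R/pR$, hence perfect. The map to $\kappa$ lifts to a map of $\delta$-rings $\Prism_R\to W(\kappa)$, which sends $d$ to a unit multiple of $p$. By the description of its basis, $\fc\otimes_{\Prism_R}W(\kappa)$ maps isomorphically onto an ideal of $W(\kappa)\otimes\cO_E$. This ring is a product of discrete valuation rings, so the ideal is principal. By Nakayama's lemma, the finitely generated ideal $\fc$ is locally principal. As it contains the non-zero divisor $d$, it is invertible.

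Since $\fd_\ell\overline A=0$, Lemma \ref{lem:different} gives a surjection $B/\fc^\ell\to\overline A[z]/(z^\ell)$. Filter its source by powers of $\fc$ and its target by powers of $z$. On each graded piece we get a surjection of invertible $\overline A$-modules, so the map is an isomorphism. Hence $d\in\fc^\ell$, and for $i\le\ell$ the ideal $\fc^i$ is the preimage of $(z^i)\subset\overline A\otimes\cO_E$. Because $z^i$ divides $F(\theta+z)$ over $\overline A$, the ideal $(z^i)$ is the $\overline A$-span of $z^i,\ldots,z^{m-1}$. This gives the basis.
\end{proof}

\begin{remark}\label{rem:sharp}
The invertibility of $\fc$ holds for every qrsp $\cO$-algebra, and the rest of the argument can be reversed. If $IB\subset\fc^\ell$, then $B/\fc^\ell=(\overline A\otimes\cO_E)/(z^\ell)$ is locally free of rank $\ell$ over $\overline A$. So $\fd_\ell$ vanishes in $\overline A$, and hence in $R_\Lambda$.
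\end{remark}

\subsection{The graded algebra of twists}

\begin{construction}
For all integers $i$ and $r$, put
\[
\Fil^rL_i=\{b\in B:\varphi(b)\in I^r\fc^i\},\qquad\sL_i=\bigoplus_{r\in\Z}\Fil^rL_i\cdot t^{-r},\qquad\sS=\bigoplus_{i\in\Z}\sL_i .
\]
Here $I^r\fc^i$ is a fractional ideal in $B[1/d]$. We have $\sL_0=\sA\otimes\cO_E$, and multiplication in $B$ makes $\sS$ a bigraded commutative $\sL_0$-algebra, functorial in $R$. We call $i$ the \emph{degree}, and refer to the other grading as the \emph{Rees grading}.
\end{construction}

\begin{proposition}\label{prop:twists}
Suppose that $|i|\le\ell$.
\begin{enumerate}
\item $\sL_i$ is a graded free $\sA$-module of rank $m$ with Hodge--Tate weights in $\{-1,0,1\}$, and in $\{0,1\}$ if $i\ge0$. Its formation commutes with base change along maps of test algebras.
\item $\Fil^0L_i=B$ if $i\le0$. If $i\ge0$, then $\Fil^0L_i$ is the preimage of $(z^i)\subset R_\Lambda\otimes\cO_E$. The pullback of $\sL_i$ along $x^{\cN}_{\dR}$ is the module $R_\Lambda\otimes\cO_E$, filtered by direct summands, with $\Fil^0=(z^{\max(i,0)})$.
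\item We have $\tau^*\sS=\bigoplus_{j\in\Z}B$. The Frobenius induces a map of graded $B$-algebras $\sigma^*\sS\to\bigoplus_{j\in\Z}\fc^j$, which is an isomorphism in degree $i$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $0\le i\le\ell$. We have $\varphi(\sum a_jb_j)=\sum\varphi(a_j)\varphi(b_j)$. So Proposition \ref{prop:divide} gives
\begin{equation}\label{eq:basis+}
\Fil^rL_i=\bigoplus_{j<i}\Fil^{r+1}A\cdot b_j\ \oplus\ \bigoplus_{j\ge i}\Fil^rA\cdot b_j .
\end{equation}

Next, choose a generator $\lambda$ of the $\cO_E$-module $\Hom(\cO_E,\Z_p)$. Then $(b,b')\mapsto\lambda(bb')$ is a perfect $A$-bilinear pairing on $B$ that commutes with $\varphi$, and $\fc^{-i}$ is the lattice dual to $\fc^i$. If $(b_j^*)$ is the basis dual to $(b_j)$, then $\fc^{-i}$ has the basis consisting of $d^{-1}\varphi(b_j^*)$ for $j<i$ and $\varphi(b_j^*)$ for $j\ge i$. Therefore
\begin{equation}\label{eq:basis-}
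\Fil^rL_{-i}=\bigoplus_{j<i}\Fil^{r-1}A\cdot b^*_j\ \oplus\ \bigoplus_{j\ge i}\Fil^rA\cdot b^*_j .
\end{equation}
Assertions (1) and (2) can be read off from \eqref{eq:basis+} and \eqref{eq:basis-}.

For every $j\in\Z$ we have $\Fil^rL_j=B$ when $r\ll0$, because $d\in\fc$. This gives the description of $\tau^*\sS$. The second map in (3) is induced by $bt^{-r}\mapsto\varphi(b)/d^r$. It carries the bases of $\sL_{\pm i}$ given by \eqref{eq:basis+} and \eqref{eq:basis-} to the bases of $\fc^{\pm i}$ used above.
\end{proof}

\section{Group schemes attached to graded algebras}\label{sec:groups}

\subsection{The big cell}\label{subsec:bigcell}

\subsubsection{}
Put $\tO=W(k)\otimes\cO_E$. The multiplication map exhibits $\cO$ as a direct factor, say $\tO=\cO\times\cO'$. Let $\tG=G_{\tO}$, and let $\tilde\mu$ be the cocharacter of $\tG$ that equals $\mu$ over $\cO$ and is trivial over $\cO'$. Write $\tilde\fg_i$ for its weight spaces in $\Lie\tG$.

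If $C$ is an $\cO$-algebra, then $C\otimes\cO_E$ is an $\tO$-algebra. The element $z$ is a unit on its $\cO'$-factor, and is nilpotent modulo $p$ on its $\cO$-factor. If $R$ is a test algebra, the map $W(k)\to R_\Lambda$ lifts uniquely to $A$, because $W(k)$ is \'etale over $\Z_p$. So $B$ and $\sS$ are $\tO$-algebras. We write $\varphi(\tilde\mu)$ for the cocharacter of $G_B$ obtained by base change along $\tO\to B\xrightarrow{\varphi}B$.

\subsubsection{}
Grade the ring of functions $\mathscr O(\tG)$ by giving $f$ degree $i$ if $f(\tilde\mu(s)g\tilde\mu(s)^{-1})=s^if(g)$. Let $M$ be the centralizer of $\tilde\mu$, and let $U^{\pm}$ be the subgroups attached to $\tilde\mu$ with Lie algebras $\bigoplus_{\pm i>0}\tilde\fg_i$. By \cite[Proposition 2.1.8]{CGP}, these are smooth closed subgroups with connected fibers, and multiplication identifies $U^-\times M\times U^+$ with an open subscheme $\widetilde\Omega\subset\tG$. The subgroup $P^-=U^-M$ is the zero scheme of the homogeneous functions of positive degree.

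\begin{lemma}\label{lem:bigcell}\
\begin{enumerate}
\item There is a graded isomorphism $\mathscr O(\widetilde\Omega)\simeq\mathscr O(M)\otimes_{\tO}\Sym\bigl(\bigoplus_{i\ne0}\tilde\fg_i^\vee\bigr)$, where $\tilde\fg_i^\vee$ has degree $i$.
\item There is a function $\chi\in\mathscr O(\tG)$ of degree $0$ that equals $1$ on $P^-$, and whose non-vanishing locus is contained in $\widetilde\Omega$.
\end{enumerate}
\end{lemma}
\begin{proof}
The algebra $\mathscr O(U^+)$ is non-negatively graded, and its augmentation ideal $\mathfrak n$ is its positive part. A homogeneous splitting of $\mathfrak n\to\mathfrak n/\mathfrak n^2$ gives a graded surjection $\Sym(\bigoplus_{i>0}\tilde\fg_i^\vee)\to\mathscr O(U^+)$. Over each local factor of $\tO$, the source is a domain and the target has the same dimension, so the map is an isomorphism. The same applies to $U^-$. This proves (1).

The ideal of $M$ and the radical ideal of $\tG\smallsetminus\widetilde\Omega$ are homogeneous and comaximal. Taking degree $0$ components gives a function $\chi$ that is $1$ on $M$ and vanishes on $\tG\smallsetminus\widetilde\Omega$. Functions of degree $0$ on $P^-=U^-\times M$ are pulled back from $M$, so $\chi=1$ on $P^-$.
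\end{proof}

We fix such an isomorphism and such a function. Note that $\chi=1$ over $\cO'$.

\subsection{Equivariant points}

\subsubsection{}
Let $D$ be a ring. Let $S=\bigoplus_{i\in\Z}S_i$ be a graded commutative $D$-algebra, equipped with a ring homomorphism $\tO\to S_0$. Assume that
\begin{center}
$S_i$ is a finite projective $D$-module for $|i|\le\ell$.
\end{center}
Nothing is assumed in the other degrees. For a $D$-algebra $C$, let $G_S^\natural(C)\subset\tG(S\otimes_DC)$ be the set of points $g$ for which $g^*:\mathscr O(\tG)\to S\otimes_DC$ is graded. This is a subgroup, and $G_S^\natural$ is an fpqc sheaf.

The proof of the next result combines Weil's construction of a group from a dense open subset with an argument for quasi-affineness in the style of Raynaud \cite{Ra}.

\begin{proposition}\label{prop:group}\
\begin{enumerate}
\item There is a unique open subgroup $G_S\subset G_S^\natural$ that is represented by a smooth $D$-group scheme with connected fibers. It is quasi-affine over $D$, its formation commutes with base change in $D$, and
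\[
\Lie G_S=\bigoplus_{|i|\le\ell}\tilde\fg_i\otimes_{\tO}S_i .
\]
\item A map $S\to S'$ of such algebras that is bijective in degrees $|i|\le\ell$ induces an isomorphism $G_S\xrightarrow{\simeq}G_{S'}$.
\end{enumerate}
\end{proposition}
\begin{proof}
For $g\in G^\natural_S(C)$, let $\nu(g)\in C$ be the norm of $g^*\chi\in S_0\otimes_DC$. Let $\Omega\subset G_S^\natural$ be the open subfunctor on which $\nu$ is invertible. Its points factor through $\widetilde\Omega$. By Lemma \ref{lem:bigcell}(1), the graded maps $\mathscr O(\widetilde\Omega)\to S\otimes_DC$ are the elements of
\begin{equation}\label{eq:coords}
M(S_0\otimes_DC)\times\prod_{0<|i|\le\ell}\tilde\fg_i\otimes_{\tO}S_i\otimes_DC .
\end{equation}
As a functor of $C$, this is the product of $\Res_{S_0/D}M$ with a vector bundle. It is therefore a smooth affine $D$-scheme with geometrically irreducible fibers. The functor $\Omega$ is a principal open subscheme of it that contains the identity section, and so has the same properties.

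Consider the map
\[
q:\Omega\times\Omega\to G_S^\natural,\qquad(a,b)\mapsto ab^{-1}.
\]
Its fiber over $g\in G_S^\natural(C)$ is the principal open subscheme of $\Omega_C$ on which $b\mapsto\nu(gb)$ is invertible. So $q$ is representable, affine and smooth, and its image $G_S$ is an open subfunctor containing $\Omega$.

Since $G_S$ is open, we can check on points over an algebraically closed field that it is a subgroup. Such a point $g$ lies in $G_S$ if and only if $g\Omega$ meets $\Omega$. If $g$ and $g'$ both lie in $G_S$, then $g\Omega\cap\Omega$ and $g'\Omega\cap\Omega$ are non-empty open subsets of an irreducible scheme. Hence $g\Omega$ meets $g'\Omega$, and $g^{-1}g'$ lies in $G_S$.

The sheaf $G_S$ receives a smooth affine surjection from the affine scheme $\Omega\times\Omega$. It is therefore a quasi-compact algebraic space with affine diagonal, smooth over $D$, with connected fibers.

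To see that it is quasi-affine, put $Y=\Spec\Gamma(G_S,\mathscr O)$. By flat base change, $G_S\times\Omega$ and $Y\times\Omega$ have the same ring of functions. Let $u$ be the function $(g,b)\mapsto\nu(gb)$. The non-vanishing locus $(G_S\times\Omega)_u$ is isomorphic to $\Omega\times\Omega$, so it is affine. Its ring of functions is the localization at $u$ of that of $G_S\times\Omega$. Hence
\begin{equation}\label{eq:qaff}
(G_S\times\Omega)_u\xrightarrow{\simeq}(Y\times\Omega)_u .
\end{equation}
Let $V\subset Y$ be the open image of the smooth map $(Y\times\Omega)_u\to Y$. Since $(G_S\times\Omega)_u$ surjects onto $G_S$, the map $G_S\to Y$ factors through $V$. Its base change along the smooth cover $(Y\times\Omega)_u\to V$ is \eqref{eq:qaff}. So $G_S\simeq V$.

The Lie algebra of $G_S$ is that of $G_S^\natural$, which is visibly as stated. Uniqueness holds because a connected group over a field has no proper open subgroups, and compatibility with base change is clear from the construction. This proves (1).

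In the situation of (2), the homomorphism $G_S^\natural\to G_{S'}^\natural$ is compatible with $\nu$, so its kernel lies in $\Omega$. By \eqref{eq:coords}, it induces an isomorphism on the open subfunctors $\Omega$. Hence it is injective, and it maps $G_S$ onto $G_{S'}$ as sheaves.
\end{proof}

\begin{example}\label{ex:invertible}
Suppose that $S=\bigoplus_i\mathfrak l^{\otimes i}$ for an invertible $S_0$-module $\mathfrak l$. Let $\mathcal P$ be the $G$-torsor over $S_0$ obtained by pushing out the $\Gm$-torsor of generators of $\mathfrak l$ along $\tilde\mu$. Then $G_S^\natural=\Res_{S_0/D}\Aut(\mathcal P)$. This group is smooth with connected fibers, so it equals $G_S$.
\end{example}

\section{The algebraicity theorem}\label{sec:main}

\subsection{Definitions}\label{subsec:defns}

\begin{construction}
For a test algebra $R$, apply Proposition \ref{prop:group} with $D=\sA$ and $S=\sS$. The Rees grading makes $G_{\sS}$ equivariant for $\Gm$, so it defines a group scheme over $R^{\cN}\otimes\Lambda$. If $R\to R'$ is a map of test algebras, then $\sS\otimes_{\sA}\sA'\to\sS'$ is bijective in degrees $|i|\le\ell$, by Proposition \ref{prop:twists}(1). So, by Proposition \ref{prop:group}(2), these group schemes are compatible with pullback. Flat descent along the cover in \eqref{sss:rees} now gives a smooth quasi-affine group scheme
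\[
\cG\to R_0^{\cN}\otimes\Lambda .
\]

Let $\mathcal P_\mu$ be the $G$-torsor over $B$ obtained by pushing out the torsor of generators of $\fc$ along $\varphi(\tilde\mu)$. It is functorial in $R$, and so defines a $\uG$-torsor over $R_0^{\Prism}\otimes\Lambda$. Propositions \ref{prop:twists}(3) and \ref{prop:group}(2), together with Example \ref{ex:invertible}, give
\[
j_{\dR}^*\cG\simeq\uG,\qquad j_{\HT}^*\cG\simeq\Aut(\mathcal P_\mu).
\]
Twisting by $\mathcal P_\mu$ identifies $B\Aut(\mathcal P_\mu)$ with $B\uG$. We thus have an isomorphism $j_{\HT}^*B\cG\simeq j_{\dR}^*B\cG$, which descends $B\cG$ to a stack
\[
\cX\to R_0^{\syn}\otimes\Lambda .
\]
This is a smooth relative Artin $1$-stack with quasi-affine diagonal. Its tangent complex is the adjoint bundle placed in cohomological degree $-1$, so it is $1$-connective.
\end{construction}

\subsubsection{}
The fixed locus of $\Gm$ on a smooth quasi-affine scheme is smooth and closed. So the sections of $\cG$ over $B\Gm$ form a smooth quasi-affine group scheme $\cG_{\mathrm{fix}}$. Likewise, the sections of a $\cG$-torsor over $B\Gm\times\Spec C$ form a smooth $C$-scheme, whose image in $\Spec C$ is open. The torsors that are trivial \'etale locally on $C$ therefore form an open substack
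\[
X^0=B\cG_{\mathrm{fix}}
\]
of the stack of sections of $\cX$ over $B\Gm$.

Along $X^0$, the adjoint bundle is locally isomorphic to the restriction of $\Lie\cG=\bigoplus_i\tilde\fg_i\otimes_{\tO}\sL_i$. By Proposition \ref{prop:twists}(1), its Hodge--Tate weights lie in $\{-1,0,1\}$. Hence \emph{the pair $(\cX\otimes\Z/p^n\Z,X^0)$ is $1$-bounded}.

\begin{definition}
The stack of \textbf{$n$-truncated $(G,\mu)$-apertures} over $R_0$ is
\[
\BT{n}=\Gamma_{\syn}(\cX\otimes\Z/p^n\Z).
\]
\end{definition}

\begin{remark}\label{rem:functorial}
The construction is functorial in pairs $(G,\mu)$ with weights in $[-\ell,\ell]$, and it commutes with products. Indeed, this is clear for $G_S^\natural$, and it passes to $G_S$ by connectedness. By Proposition \ref{prop:group}(2), it is compatible with decreasing $N$ in case (I). For the same reason, the two cases agree when $\ell=1$.

If $E=\Q_p$, then $\fc=I$, and $\sL_i$ is the $i$-th power of the tautological line bundle. In that case $\cX=BG$ and $X^0$ is the locus of torsors of type $\mu$. We recover the stacks of \cite{GM}, up to the sign convention for $\mu$.
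\end{remark}

\subsection{The attractor}

\begin{definition}
For a discrete $p$-nilpotent $R_0\otimes\Lambda$-algebra $C$, let $P_\mu(C)$ be the set of $\gamma\in G(C\otimes\cO_E)$ such that
\[
\gamma^*f\in(z^{\min(i,\ell)})\quad\text{for every }f\in\mathscr O(\tG)\text{ of degree }i>0 .
\]
By Lemma \ref{lem:different}, this defines a closed subscheme $P_\mu\subset\uG$.
\end{definition}

\begin{lemma}\label{lem:P}
The set $P_\mu(C)$ consists of the points of $\widetilde\Omega(C\otimes\cO_E)$ whose coordinates of degree $i>0$ lie in $(z^i)$. The function $\chi$ is invertible at every such point. In particular, $P_\mu$ is smooth, of codimension $\delta$ in $\uG$.
\end{lemma}
\begin{proof}
A point $\gamma\in P_\mu(C)$ reduces modulo $z$ to a point of $P^-$, so $\gamma^*\chi\equiv1\pmod z$. On the $\cO$-factor $z$ is nilpotent, and on the $\cO'$-factor $\chi=1$. So $\gamma^*\chi$ is a unit, and $\gamma$ lies in $\widetilde\Omega$. A coordinate of degree $i$, where $0<i\le\ell$, is a homogeneous element of $\mathscr O(\tG)[1/\chi]$. Hence its value at $\gamma$ lies in $(z^i)$.

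Conversely, a homogeneous function of degree $i>0$ on $\widetilde\Omega$ is a sum of monomials in each of which the coordinates of positive degree have total degree at least $i$. So a point satisfying the condition on coordinates lies in $P_\mu(C)$. The last assertion holds because $(C\otimes\cO_E)/(z^i)$ is free of rank $i$ for $i\le\ell$.
\end{proof}

\begin{proposition}\label{prop:attractor}
Restriction to the open point identifies the group of sections of $\cG$ over $\Aff^1/\Gm\times\Spec C$ with $P_\mu(C)$. Moreover, $X^-\to X$ is the map $BP_\mu\to B\uG$.
\end{proposition}
\begin{proof}
By flat descent we may assume that $C$ is an $R_\Lambda$-algebra for a test algebra $R$. A section $g$ gives a graded map $\mathscr O(\tG)\to\sS\otimes_{\sA}C[t]$ with image in Rees degree $0$. Setting $t=1$ gives a point $\gamma\in G(C\otimes\cO_E)$.

The part of $\sL_i\otimes_{\sA}C[t]$ in Rees degree $0$ is spanned by the elements $bt^{-r}\otimes ct^r$ with $r\ge0$ and $b\in\Fil^rL_i$. For $i>0$ we have $\Fil^rL_i\subset\Fil^0L_{\min(i,\ell)}$. So Proposition \ref{prop:twists}(2) shows that $\gamma\in P_\mu(C)$. The element $g^*\chi\in(C\otimes\cO_E)[t]$ is constant, equal to $\gamma^*\chi$, and is thus a unit by Lemma \ref{lem:P}. Therefore $g$ is a section of $\Omega$. By \eqref{eq:coords}, Proposition \ref{prop:twists}(2) and Lemma \ref{lem:P}, the sections of $\Omega$ over $\Aff^1/\Gm\times\Spec C$ map bijectively onto $P_\mu(C)$.

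The same identification holds for animated $C$. Indeed, the cotangent complex of the functor of sections is the quotient by $\Fil^1$ of the filtered cotangent bundle of $\cG$ \cite[\S 4.6]{GM}. This is a vector bundle, so the functor is smooth and is determined by its classical truncation.

It remains to see that a $\cG$-torsor $\mathcal T$ over $\Aff^1/\Gm\times\Spec C$ is trivial if its restriction to $B\Gm\times\Spec C$ is. By smoothness we may take $C$ discrete. View $\mathcal T$ as a quasi-affine scheme over $\Aff^1_C$ with an action of $\Gm$. Smoothness and the linear reductivity of $\Gm$ extend an equivariant section over $t=0$ to compatible equivariant sections over $t^r=0$ for all $r$. The resulting graded maps $\Gamma(\mathcal T,\mathscr O)\to C[t]/(t^r)$ stabilize in each degree. They therefore give an equivariant map $\Aff^1_C\to\Spec\Gamma(\mathcal T,\mathscr O)$. The preimage of the open subscheme $\mathcal T$ is $\Gm$-stable and contains the locus $t=0$, so it is all of $\Aff^1_C$.
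\end{proof}

\begin{remark}\label{rem:schubert}
Suppose that $(G,\mu)$ is the base change of a split reductive group and a cocharacter over $\Z$. The stabilizer of $\mu(z)$ in the affine Grassmannian is $G(C[[z]])\cap\mu(z)G(C[[z]])\mu(z)^{-1}$. It consists of the $\gamma$ with $\gamma^*f\in(z^i)$ for all $f$ of degree $i>0$. The proof of Lemma \ref{lem:P} describes it by the same conditions on coordinates as $P_\mu$. So both groups are preimages of the same subgroup of $G(C[z]/(z^\ell))$, and $\uG/P_\mu\simeq\Gr_\mu$.
\end{remark}

\subsection{Representability}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
We apply Theorem \ref{thm:GM}. The stacks $X^0=B\cG_{\mathrm{fix}}$ and $X^-=BP_\mu$ are quasi-compact. So $\BT{n}$ is a quasi-compact, locally almost finitely presented derived $p$-adic formal Artin $1$-stack over $R_0$, with quasi-affine diagonal. By Proposition \ref{prop:attractor}, part (2) of that theorem gives the Cartesian square of Theorem \ref{thm:B}.

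The map $BP_\mu\to B\uG$ is representable and smooth of relative dimension $\delta$. By the formula for the cotangent complex of a Weil restriction \cite[\S 3.5]{GM}, the cotangent complex of $\BT{n}$ at a $C$-valued point is locally isomorphic to $(C/{}^{\mathbb L}p^n)^{\oplus\delta}[-1]$. This is perfect, of Tor amplitude $[0,1]$ and Euler characteristic $0$. Hence $\BT{n}$ is smooth over $R_0$ of relative dimension $0$, and in particular it is classical. As both stacks are smooth, we can check over $k$ that $\BT{n+1}\to\BT{n}$ is smooth and surjective. There it follows from Theorem \ref{thm:GM}(3).

Finally, consider case (II). For $p$-nilpotent $C$, the tower $(C/{}^{\mathbb L}p^n)_n$ is pro-isomorphic to $C$. So the limit over $n$ of the Cartesian squares is the analogous square for $\BT{\infty}$, $BP_\mu$ and $B\uG$. Apply it to a square-zero extension of Artin local rings, with trivial divided powers. It shows that the lifts of an aperture correspond to the lifts of a point of a smooth space of relative dimension $\delta$. The deformation functor of a point of $\BT{\infty}(\kappa)$ is therefore set-valued and formally smooth, with tangent space of dimension $\delta$. It preserves fiber products along surjections, because each Artin stack $\BT{n}$ does. Schlessinger's criterion completes the proof.
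\end{proof}

\begin{example}
Let $G$ be split of type $G_2$, $F_4$ or $E_8$, and let $\mu$ be the coroot of the highest root. Then $\fg_2$ has rank $1$, and $\fg_1$ has rank $4$, $14$ or $56$. For every ramified $E$, we obtain smooth stacks over $\cO_E/\fd_2$ whose universal deformation rings have relative dimension $6$, $16$ or $58$.
\end{example}

\section{Explicit descriptions of $\BT{\infty}(R)$}\label{sec:explicit}

In this section and the next, we are in case (II).

\subsection{The quasiregular semiperfectoid case}

Let $R$ be a test algebra. The torsor $\mathcal P_\mu$ is canonically trivial over $B[1/\fc]$. If $\xi$ generates $\fc$, this identifies its sections with $\varphi(\tilde\mu)(\xi)G(B)$, and its automorphism group with $\varphi(\tilde\mu)(\xi)G(B)\varphi(\tilde\mu)(\xi)^{-1}$. Let $H(R)\subset G(B)$ be the preimage of $P_\mu(R)\subset G(R\otimes\cO_E)$.

\begin{lemma}\label{lem:H}
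An element $\gamma\in G(B)$ lies in $H(R)$ if and only if $\varphi(\gamma)\in\Aut(\mathcal P_\mu)$. In that case $\gamma$ is the pullback along $j_{\dR}$ of a section of $\cG$ over $R^{\cN}$, and the pullback of this section along $j_{\HT}$ is $\varphi(\gamma)$.
\end{lemma}
\begin{proof}
The condition $\varphi(\gamma)\in\Aut(\mathcal P_\mu)$ says that $\varphi(\gamma^*f)\in\fc^i$ for every $f$ of degree $i$. Equivalently, $\gamma^*f\in\Fil^0L_i$ for all such $f$, so that $\gamma$ extends to a section of $G_{\sS}^\natural$ over $(\Spec\sA)/\Gm$. By Proposition \ref{prop:twists}(2), this implies that $\gamma\in H(R)$.

Conversely, let $\gamma\in H(R)$. By Lemma \ref{lem:P}, $\gamma^*\chi$ is a unit in $R\otimes\cO_E$, and hence in $B$. By the same lemma and Proposition \ref{prop:twists}(2), the coordinates of $\gamma$ of degree $i$ lie in $\Fil^0L_i$. So $\gamma$ extends to a section of $\Omega\subset G_{\sS}$. Its two pullbacks are given by Proposition \ref{prop:twists}(3).
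\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}(1)]
Take the limit over $n$ in Theorem \ref{thm:GM}(4), and use Proposition \ref{prop:attractor}. We find that a section of $(\cX,X^0)$ over $R^{\cN}$ amounts to a $\uG$-torsor over $\Spf\Prism_R$ together with a reduction to $P_\mu$ over $R$. The $P_\mu$-torsor is trivial $p$-completely \'etale locally on $R$. The resulting trivialization lifts to $\Prism_R$, since $\uG$ is smooth and affine and $\Prism_R\to R$ is Henselian. On the $p$-completely \'etale site of $R$, these sections therefore form the classifying stack of the sheaf $H$.

A descent of the trivial section to $R^{\syn}$ is a trivialization of $\mathcal P_\mu$. Locally, this is an element $\Phi\in G(B)\varphi(\tilde\mu)(\xi)^{-1}$. By Lemma \ref{lem:H}, $\BT{\infty}$ is the quotient of the sheaf of such elements by the action
\[
\Phi\mapsto\gamma\,\Phi\,\varphi(\gamma)^{-1}\qquad(\gamma\in H).
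\]
This quotient maps to the stack of pairs $(Q,\Phi)$ in the theorem, and the map is faithful and locally essentially surjective. It is also full. For if $\gamma\in G(B)$ satisfies $\Phi'=\gamma\Phi\varphi(\gamma)^{-1}$, then $\varphi(\gamma)=\Phi'^{-1}\gamma\Phi$ lies in $\Aut(\mathcal P_\mu)$, and so $\gamma\in H$ by Lemma \ref{lem:H}.
\end{proof}

\subsection{The perfect case}

\begin{proof}[Proof of Theorem \ref{thm:C}(2)]
Here $\Prism_R=W(R)$. With $m'=m/e$, we have $B=\prod_{j\in\Z/m'\Z}B_j$, where $B_0=W_{\cO_E}(R)$ is the $\cO$-factor and $\varphi$ maps $B_j$ isomorphically onto $B_{j+1}$. On $B_0$ we have $\varphi^{m'}=\varphi_E$. The ideal $\fc$ is generated by $\pi$ on $B_1$ and is the unit ideal on any other factor.

So a pair $(Q,\Phi)$ consists of torsors $Q_j$, isomorphisms $\varphi^*Q_j\simeq Q_{j+1}$ for $j\ne0$, and an isomorphism $\varphi^*Q_0[1/\pi]\simeq Q_1[1/\pi]$. Such data are equivalent to the torsor $Q_0$ with the composite isomorphism $\varphi_E^*Q_0[1/\pi]\simeq Q_0[1/\pi]$. The local condition in (1) says that this composite has the form $g\cdot\varphi_E(\mu)(\pi)^{-1}$ in some trivialization. Since $\varphi_E$ is bijective, any element of the double coset can be put in this form by changing the trivialization.
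\end{proof}

\section{The classification of $p$-divisible $\cO_E$-modules}\label{sec:pdiv}

\subsection{From apertures to $p$-divisible groups}

\subsubsection{}
Let $(G,\mu)$ be as in Theorem \ref{thm:D}, with $\cO=\cO_E$. Its adjoint weights $a_j-a_{j'}$ lie in $[-\ell,\ell]$. We will use two further results of \cite{GM}.
\begin{enumerate}
\item[(a)] For a discrete semiperfectoid ring $R$, the category of vector bundles on $R^{\cN}$ with Hodge--Tate weights in $\{0,1\}$ is equivalent to that of pairs $(\mathsf M,\Fil^0)$. Here $\mathsf M$ is a finite projective $\Prism_R$-module, and $\Fil^0$ is a direct summand of $\mathsf M_R=\mathsf M\otimes_{\Prism_R}R$. See \cite[\S 5.7]{GM}.
\item[(b)] For a discrete $p$-nilpotent ring $C$, the category of vector bundles on $C^{\syn}$ with Hodge--Tate weights in $\{0,1\}$ is equivalent to that of $p$-divisible groups over $C$. The rank corresponds to the height, and $\gr^{-1}$ of the Hodge filtration corresponds to the Lie algebra. See \cite[\S 11]{GM}; over quasisyntomic rings this goes back to Ansch\"utz--Le Bras \cite{ALB}.
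\end{enumerate}

\begin{construction}
The modules $\bigoplus_j\sL_{a_j}$ descend to a vector bundle $\mathcal V$ on $R_0^{\cN}$, with an action of $\cO_E$ and with Hodge--Tate weights in $\{0,1\}$. Over the factor $\cO'$ all the $\sL_i$ coincide with $\sL_0$. So a point of $\cG$ is a matrix with $(j,j')$-entry in $\sL_{a_j-a_{j'}}$, and $\cG$ acts on $\mathcal V$.

We have $j_{\dR}^*\mathcal V=B^h$, and $j_{\HT}^*\mathcal V=\bigoplus_j\fc^{a_j}$ is the bundle associated with $\mathcal P_\mu$. Therefore twisting $\mathcal V$ by an object of $\BT{\infty}(C)$ gives a vector bundle on $C^{\syn}$ with an action of $\cO_E$ and with Hodge--Tate weights in $\{0,1\}$. By (b), this is a $p$-divisible group of height $hm$ with an action of $\cO_E$.
\end{construction}

\begin{proof}[Proof of Theorem \ref{thm:D}]
Both groupoids satisfy quasisyntomic descent, so we may assume that $C=R$ is semiperfectoid. Keep the notation $B=\Prism_R\otimes\cO_E$, although this may now be an animated ring.

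The group $P_\mu$ consists of the invertible matrices whose $(j,j')$-entry lies in $(z^{a_j-a_{j'}})$ whenever $a_j>a_{j'}$. In the ring $(R\otimes\cO_E)/(z^{a_j})=R[z]/(z^{a_j})$, this ideal is the annihilator of $z^{a_{j'}}$. So $P_\mu$ is the stabilizer of the submodule
\begin{equation}\label{eq:standard}
\bigoplus_j(z^{a_j})\subset(R\otimes\cO_E)^h .
\end{equation}
By Theorem \ref{thm:GM}(4), a section of $(\cX,X^0)$ over $R^{\cN}$ is thus a locally free $B$-module $\mathsf M$ of rank $h$, together with a submodule $\Fil^0\subset\mathsf M_R$ such that the pair is flat locally isomorphic to \eqref{eq:standard}. By Proposition \ref{prop:twists}(2), the corresponding twist of $\mathcal V$ is given by the same pair under (a).

It follows that twisting $\mathcal V$ is a fully faithful functor into the groupoid of vector bundles with $\cO_E$-action, both over $R^{\cN}$ and over $R^{\Prism}$. Taking equalizers, the same holds over $R^{\syn}$. The essential image consists of the $p$-divisible groups with $\cO_E$-action whose pair $(\mathsf M,\Fil^0)$ is of the kind just described. Their Lie algebras $\mathsf M_R/\Fil^0$ have the form stated in the theorem.

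Conversely, take a $p$-divisible group as in the theorem, with pair $(\mathsf M,\Fil^0)$. Let $\kappa$ be the residue field at a closed point of $\Spec\Prism_R$; it is a perfect quotient of $R$. The Dieudonn\'e module of the fiber over $\kappa$ is torsion free, and its Frobenius permutes the factors of $W(\kappa)\otimes\cO_E$ transitively. So it is free of rank $h$ over $W(\kappa)\otimes\cO_E$. Lifting a basis of its reduction gives a map $B^h\to\mathsf M$ between projective $\Prism_R$-modules of rank $hm$. This map is an isomorphism at the given point, and hence near it. So $\mathsf M$ is locally free of rank $h$ over $B$.

Finally, over a semilocal ring, two surjections from a finite free module onto the same module differ by an automorphism of the source. Applied to $\mathsf M_R\to\mathsf M_R/\Fil^0$, this shows that $(\mathsf M_R,\Fil^0)$ is flat locally isomorphic to \eqref{eq:standard}.
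\end{proof}

\subsection{Exceptional groups}

\begin{corollary}
Let $G$ and $\mu$ be as in the introduction, with $\ell\le e$. Let $G\to\GL_h$ be a closed immersion such that the weights of $\mu$ on $\cO^h$ lie in $[0,\ell]$. Then every $(G,\mu)$-aperture over a discrete $p$-nilpotent $\cO/\fd_\ell\cO$-algebra gives rise functorially to a $p$-divisible group of height $hm$ with an action of $\cO_E$. Over a perfect field, the deformation space of the aperture is a closed formal subscheme of that of this $p$-divisible group.
\end{corollary}
\begin{proof}
Over $\cO$, the image of $\mu$ is conjugate to a diagonal cocharacter. Conjugation over $\tO$ identifies the corresponding groups $\cG$ and torsors $\mathcal P_\mu$, and hence the corresponding stacks $\cX$. So the first assertion follows from Remark \ref{rem:functorial} and Theorem \ref{thm:D}.

By Theorem \ref{thm:B} and Lemma \ref{lem:P}, the tangent space of the deformation functor over $\kappa$ is $\bigoplus_{i>0}\fg_i\otimes_{\cO}\kappa[z]/(z^i)$. This injects into the analogous space for $\GL_h$, because each $\fg_i$ is a direct summand of the corresponding weight space of $\mathfrak{gl}_h$. Forgetting the action of $\cO_E$ is injective on deformations, by the rigidity of homomorphisms of $p$-divisible groups. So the map of deformation rings is surjective.
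\end{proof}

For example, take $G=E_8\times\Gm$, acting on the sum of the adjoint representation of $E_8$ and the trivial one, with $\Gm$ acting by scalars. Let $\mu$ be the coroot of the highest root on the first factor and $s\mapsto s^2$ on the second. Its weights lie in $[0,4]$. So, whenever $e\ge4$, the $58$-dimensional deformation spaces of type $E_8$ are realized over $\cO_E/\fd_4$ inside deformation spaces of $p$-divisible groups.

\end{document}
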